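\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sC}{\mathsf C}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Bloch's principle for jet differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The method of Green, Griffiths and Demailly proves the degeneracy of entire curves by imposing on them one differential equation after another. We show that this method also controls holomorphic discs, in every dimension. On a projective variety without rational curves, every disc satisfies, up to an error exponentially small in its area, a fixed differential system on which the method cannot be continued. Hence, whenever the method proves algebraic degeneracy on such a variety, the variety is pseudo-Kobayashi hyperbolic, as Lang conjectured. We also prove that an arbitrary projective manifold is Kobayashi hyperbolic modulo its Green--Griffiths locus.
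\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

According to Bloch \cite{Bl}, a theorem about holomorphic maps from $\C$ should be the shadow of a theorem about maps from the unit disc $\D$. For a compact target with no entire curve at all, Brody's lemma \cite{Br} confirms this. The difficulty begins when entire curves exist but lie in a proper subvariety $Z$. One then expects the Kobayashi pseudodistance to be non-degenerate outside $Z$. For varieties of general type this is a conjecture of Lang \cite{La}, and McQuillan \cite{Mc} formulates it in general as the Bloch principle.

The main general tool for proving that entire curves lie in a subvariety is the following theorem \cite{GG,SY,D1}.

\begin{thm}[Green--Griffiths, Siu--Yeung, Demailly]\label{thm:van}
Let $Y$ be a projective manifold, and let $P$ be a jet differential on $Y$ with values in the dual of an ample line bundle. Then $P(f)\equiv0$ for every holomorphic map $f:\C\to Y$.
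\end{thm}

In general this theorem has to be applied repeatedly. The first jet differentials cut out a differential equation. On this equation one finds new jet differentials, which do not extend to $Y$, and so on \cite{D3}. An entire curve satisfies each equation exactly, so the process continues. A large disc satisfies the first equation only approximately, and the differentials of the second generation are not even defined on it. The problem studied here is whether the conclusions of this method nevertheless hold for discs. The obstacle, namely the control of approximate solutions, is pointed out in the introduction of \cite{Mc}.

To state our answer, we fix some terminology. Let $X\subset\PP^M$ be a projective variety. Let $\cE$ be the sheaf of jet differentials of all orders on $\PP^M$. In affine coordinates it is the polynomial ring $\C[x_a,x_a',x_a'',\dots]$ with its derivation $d$. An \emph{equation} on $X$ is a quasi-coherent ideal $\fp\subset\cE$ which contains the ideal of $X$, is stable under $d$, and defines an integral subscheme of $\Spec\cE$. Its \emph{support} $|\fp|\subset X$ is the closure of the image of this subscheme. We write $\cR=\cE/\fp$. We denote by $K$ the field of fractions of $\cR$, and by $\sC\subset K$ the kernel of $d$, that is, the field of first integrals.

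\begin{defn}\label{def:gt}
The equation $\fp$ is \emph{of general type} if
$$H^0(\PP^M,\sC\cR\otimes\cO(-1))\neq0,$$
where $\sC\cR$ is the sheaf of subrings of $K$ generated by $\sC$ and $\cR$.
\end{defn}

Thus $\fp$ is of general type exactly when the method can be continued on $\fp$, first integrals being allowed as coefficients. For $f\in\Hol(\D,X)$ and $0<\rho<1$, let $\Area_\rho(f)$ be the Fubini--Study area of $f$ on $\{|z|<\rho\}$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X\subset\PP^M$ be a projective variety without rational curves. Then there are equations $\fp_1,\dots,\fp_s$ on $X$, where $s\geq0$, with the following two properties.
\begin{enumerate}
\item No $\fp_j$ is of general type.
\item Let $P\in H^0(\PP^M,\cE(l))$ belong to every $\fp_j$, and let $0<\rho<1$. Then there are $\theta>0$ and $C>0$ such that
$$\|P(f)(z)\|\leq C\exp(-\theta\,\Area_\rho(f))$$
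for all $f\in\Hol(\D,X)$ and $|z|\leq\rho$.
\end{enumerate}
\end{thm}

Let us first see that this contains the statement for the plane. Let $f:\C\to X$ be non-constant, let $a\in\C$, and put $f_n(z)=f(a+nz)$. The area of $f$ is infinite, since $X$ has no rational curve. Hence $P(f_n)(0)\to0$ for every $P$ as in (2). But $P(f_n)(0)$ is a polynomial in $n$, so it is zero. Taking $n=1$ we get $P(f)\equiv0$. Therefore $f$ solves one of the equations $\fp_j$.

We turn to hyperbolicity. For a Zariski closed set $Z\subset\PP^M$, choose forms $g_\alpha$ of one degree which generate its ideal sheaf, and put $h_Z=(\sum\|g_\alpha\|^2)^{1/2}$. Following \cite{Ko}, $X$ is \emph{hyperbolic modulo} $Z$ if the Kobayashi pseudodistance of distinct points is positive unless both lie in $Z$. It is \emph{pseudo-Kobayashi hyperbolic} if this holds for some $Z\subsetneqq X$. It is \emph{taut modulo} $Z$ if every sequence in $\Hol(\D,X)$ either has a locally uniformly convergent subsequence or approaches $Z$ locally uniformly.

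\begin{thm}\label{thm:hyp}
In Theorem \ref{thm:main}, put $Z=|\fp_1|\cup\dots\cup|\fp_s|$. For every $0<\rho<1$ there are $\theta>0$ and $C>0$ such that
\begin{equation}\label{eq:hyp}
h_Z(f(z))\,(1+\|f'(z)\|)\leq C\exp(-\theta\,\Area_\rho(f))
\end{equation}
for all $f\in\Hol(\D,X)$ and $|z|\leq\rho$. Moreover, $X$ is taut modulo $Z$ and hyperbolic modulo $Z$. In particular, if every equation with support $X$ is of general type, then $X$ is pseudo-Kobayashi hyperbolic.
\end{thm}

We give two applications. The first concerns Demailly's criterion. Let $(Y_k,V_k)$ be the Demailly jet spaces of a projective manifold $Y$, with projections $\pi_k:Y_k\to Y$ and singular loci $Y_k^{\rm sing}$ \cite{D1}. Let $B\subset Y_k$ be a subvariety such that $TB\cap V_k$ is non-zero at a general point. We denote by $B^{(1)}\subset Y_{k+1}$ the closure of $P(TB\cap V_k)$, taken over a small Zariski open subset of $B$. We put $B^{(j+1)}=(B^{(j)})^{(1)}$. Fix an ample line bundle $H$ on $Y$, and consider the following property.

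\begin{quote}
(D) Suppose that $B\subset Y_k$ dominates $Y$, and that all the $B^{(j)}$ are defined and are not contained in the singular loci. Then, for some $j,m\geq1$, the bundle $\cO_{Y_{k+j}}(m)\otimes\pi_{k+j}^*H^{-1}$ has a non-zero section on a desingularization of $B^{(j)}$.
\end{quote}

These are the sections which Demailly \cite{D2,D3} obtains from holomorphic Morse inequalities when $Y$ is strongly of general type. He deduces from them that all entire curves lie in a proper subvariety. We use only (D) itself.

\begin{cor}\label{cor:dem}
Let $Y$ be a projective manifold with the property {\rm(D)}. Suppose that $Y$ has a generically finite morphism to a projective variety without rational curves. Then $Y$ is pseudo-Kobayashi hyperbolic.
\end{cor}

The second application shows that the hypothesis of Theorem \ref{thm:hyp} can be checked. Here the first integrals in Definition \ref{def:gt} are needed, already for a product of two curves.

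\begin{cor}\label{cor:ab}
Let $A$ be an abelian variety, and let $Y$ be a projective manifold with ample cotangent bundle, or a point. Let $X\subset A\times Y$ be a closed subvariety. Let $Z$ be the union of all orbits, contained in $X$, of non-zero abelian subvarieties of $A$. Then $Z$ is Zariski closed, \eqref{eq:hyp} holds, and $X$ is taut and hyperbolic modulo $Z$. If $X$ is of general type, then $Z\neq X$.
\end{cor}

When $Y$ is a point, the tautness is a theorem of Yamanoi \cite{Y1}. In that case only the estimate \eqref{eq:hyp} is added.

The first step of the method needs no assumption on rational curves. Let $Y$ be a projective manifold. Let $E_k\subset Y$ be the set of base points of those $k$-jets, with non-zero first derivative, which are annihilated by all jet differentials of order at most $k$ with values in $H^{-1}$. The \emph{Green--Griffiths locus} of $Y$ is $\bigcap_k\overline{E_k}$ (cf.\ \cite{DR}).

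\begin{thm}\label{thm:gg}
Let $Y\subset\PP^M$ be a projective manifold with Green--Griffiths locus $Z$. There are $a>0$ and $C>0$ such that $h_Z(f(0))^a\|f'(0)\|\leq C$ for all $f\in\Hol(\D,Y)$. In particular, $Y$ is hyperbolic modulo $Z$.
\end{thm}

We add some remarks on earlier work. The Bloch principle with a non-empty exceptional set was first established by Bloch and Cartan \cite{Bl,Ca} for the complement of $n+2$ hyperplanes in $\PP^n$. See \cite{EXZ} for recent progress on that case. McQuillan \cite{Mc} proved it for all quasi-projective surfaces. Yamanoi proved it for subvarieties of abelian varieties \cite{Y1} and of semi-abelian varieties \cite{Y2}. For jet differentials of order one, Theorem \ref{thm:gg} is a classical consequence of the Ahlfors--Schwarz lemma. We have not found the case of higher order in the literature, nor any version of Theorem \ref{thm:main}.

The idea of our proof comes from \cite{Y2}. Yamanoi does not try to extract an entire curve from a family of discs. He takes a smallest algebraic set in the jet spaces which the family approaches, and studies it by estimates that are uniform in the disc. We apply this idea to all discs at once, and we require the approach to be exponentially fast. The limit is then a differential ideal. Our main proposition says that the vanishing theorem remains true on this limit, although no disc need lie in it. The use of differential algebra over the field of first integrals is in the spirit of Buium \cite{Bu}.

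We do not prove Lang's conjecture or the Bloch principle in general. We produce no new jet differentials, and we do not know whether Corollary \ref{cor:dem} holds without its assumption on rational curves. In Theorem \ref{thm:hyp} that assumption cannot be dropped (Remark \ref{rem:blow}).

The paper is organized as follows. Sections \ref{sec:eq}--\ref{sec:small} are preparations. Section \ref{sec:main} contains the main proposition, and Theorems \ref{thm:main} and \ref{thm:hyp} are deduced in Section \ref{sec:pf}. The last three sections prove Corollary \ref{cor:dem}, Corollary \ref{cor:ab} and Theorem \ref{thm:gg}.

\begin{conv}
Varieties are irreducible and defined over $\C$. We write $\D(a,t)=\{|z-a|<t\}$ and $\D(t)=\D(0,t)$. The bundles $\cO(l)$ carry their Fubini--Study metrics. The homogeneous coordinates are $X_0,\dots,X_M$, and $U_i=\{X_i\neq0\}$. We put $c_0=(M+1)^{-1/2}$, so that $\max_i\|X_i\|\geq c_0$ everywhere. The letter $C$ denotes positive constants which do not depend on the disc $f$, the point $z$ or the radii $r,R$.
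\end{conv}

\section{Jet differentials and differential equations}\label{sec:eq}

For $P\in H^0(\PP^M,\cE(l))$ and $f\in\Hol(\D,\PP^M)$, substitution gives a holomorphic section $P(f)$ of $f^*\cO(l)$. In a chart we have $(dP)(f)=P(f)'$. If $P_1,P_2\in H^0(\cE(l))$, then $P_1dP_2-P_2dP_1$ is a well defined section of $\cE(2l)$. In particular, $W_{ij}=X_idX_j-X_jdX_i$ satisfies $\sum_{i<j}\|W_{ij}(f)\|^2=\|f'\|^2$.

All our sheaves are quasi-coherent. So a section on $U_i$ becomes global after multiplication by a power of $X_i$.

\begin{lem}\label{lem:ritt}
Let $\mathcal I\subset\cE$ be a radical quasi-coherent ideal which is stable under $d$ and contains the ideal of $X$. Then $\mathcal I$ is the intersection of finitely many equations on $X$, none of which contains another.
\end{lem}

\begin{proof}
By the Ritt--Raudenbush theorem, a radical differential ideal of the ring $\cE(U_i)$ is a finite intersection of prime differential ideals \cite[Ch.~VII]{Ka}. The minimal ones agree on the overlaps $U_i\cap U_j$.
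\end{proof}

We call these equations the \emph{components} of $\mathcal I$. An equation $\fp$ determines a point $\xi\in X(K)$, whose Zariski closure over $\C$ is $|\fp|$. The field $K$ is generated by the coordinates of $\xi$ and their derivatives.

\begin{lem}\label{lem:alg}
Let $L\subset K$ be the field of fractions of the ring $S=H^0(\PP^M,\sC\cR)$. If $\xi$ is algebraic over $L$, then $\fp$ is of general type. In particular, this is the case if $d\xi=0$.
\end{lem}

\begin{proof}
Let $\mathcal Y\subset\PP^M_S$ be the closure of $\xi$. Its fibre over $L$ is a closed point. By flat base change, $H^0(\mathcal Y,\cO(-1))\otimes_SL\neq0$. On $U_i$, the coordinate ring of $\mathcal Y$ is contained in $\sC\cR(U_i)$. Hence $\sC\cR(-1)$ has a non-zero section. If $d\xi=0$, then $\xi$ is defined over $\sC\subset L$.
\end{proof}

\section{Nevanlinna theory}\label{sec:nev}

Put $\cL=\frac1{2\pi}\Delta$. For $f\in\Hol(\D,\PP^M)$, let $\mu=\frac1\pi\|f'\|^2dx\,dy$ be its area measure. A non-zero holomorphic section $\sigma$ of $f^*\cO(l)$ satisfies $\cL\log\|\sigma\|\geq-l\mu$, with equality away from its zeros. For $|z|<r<1$ we put
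$$G_r(z)=\int_{\D(r)}\log\left|\frac{r^2-\bar wz}{r(z-w)}\right|d\mu(w).$$
Then $G_r\geq0$ and $\cL G_r=-\mu$. The value $G_r(z)$ increases with $r$, and $G_r(0)$ is the Nevanlinna characteristic of $f$. For $r<R$, the harmonic function on $\D(r)$ with boundary values $G_R$ is $G_R-G_r$. We write $\ell(r)=\log\frac1{1-r}$.

We need the following form of Borel's growth lemma.

\begin{lem}\label{lem:borel}
Let $g\geq0$ be an increasing function on $[r_0,1)$. There are $r,R$ with $r_0\leq r<R\leq(1+r_0)/2$ such that
$$R-r=\frac{1-r_0}{4(1+g(r))},\qquad g(R)-g(r)\leq1+g(r).$$
\end{lem}

\begin{proof}
Put $r_{n+1}=r_n+(1-r_0)/(4(1+g(r_n)))$. As long as $1+g$ more than doubles at each step, we have $1+g(r_n)\geq2^n$ and $r_{n+1}\leq(1+r_0)/2$. Since $g$ is bounded on $[r_0,(1+r_0)/2]$, the doubling fails at some first step. We take $(r,R)=(r_n,r_{n+1})$ at that step.
\end{proof}

From here to the end of Section \ref{sec:pf}, $X\subset\PP^M$ has no rational curves. This assumption enters only through the next lemma.

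\begin{lem}\label{lem:area}
For every $a>0$ there is $C_a>0$ such that $\|f'(0)\|\leq C_a$ for all $f\in\Hol(\D,X)$ with $\mu(\D)\leq a$.
\end{lem}

\begin{proof}
Otherwise Brody's reparametrization \cite{Br} gives a non-constant map $\C\to X$ of area at most $a$. Such a map extends to $\PP^1$.
\end{proof}

It follows that any polynomial in the jets of $f$ is negligible against $e^{G_R}$.

\begin{lem}\label{lem:jet}
Let $\varepsilon>0$. There is $c>0$ with the following property. Let $f\in\Hol(\D,X)$ and $|z|<R<1$, and put $t=c(R-|z|)e^{-\varepsilon G_R(z)}$. Then:
\begin{enumerate}
\item $\D(z,2t)\subset\D(R)$, and $\|X_i\circ f\|\geq c_0/2$ on $\D(z,2t)$ for some $i$;
\item $G_R\geq\frac13G_R(z)-1$ on $\D(z,t)$.
\end{enumerate}
Moreover, for every $P\in H^0(\cE(l))$ there is $C>0$, depending on $P$ and $\varepsilon$, such that
\begin{equation}\label{eq:jet}
\log\|P(f)(z)\|\leq\varepsilon G_R(z)+C\log\frac1{R-|z|}+C.
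\end{equation}
\end{lem}

\begin{proof}
We may assume that $f$ is not constant, so that $G_R(z)>0$. Put $\delta=R-|z|$ and $t_0=\delta e^{-\varepsilon G_R(z)}$. Comparing the Green functions of $\D(z,\delta)$ and $\D(R)$, we get
$$G_R(z)\geq\int_0^\delta\mu(\D(z,s))\frac{ds}s\geq\varepsilon G_R(z)\,\mu(\D(z,t_0)).$$
Hence $\mu(\D(z,t_0))\leq1/\varepsilon$. By Lemma \ref{lem:area}, we have $\|f'\|\leq2C_{1/\varepsilon}/t_0$ on $\D(z,t_0/2)$.

We take $c$ small. Then $f(\D(z,2t))$ has small diameter, which gives (1). Also, the Green potential of $\mu$ in $\D(z,2t)$ is at most $1$ at $z$. The difference between $G_R$ and this potential is a non-negative harmonic function on $\D(z,2t)$. So (2) follows from Harnack's inequality.

By (1), the affine coordinates of $f$ in $U_i$ are bounded on $\D(z,2t)$. Cauchy's estimates give $\|P(f)(z)\|\leq Ct^{-m}$, where $m\geq1$ depends only on $P$. We get \eqref{eq:jet} by starting from $\varepsilon/m$.
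\end{proof}

\section{The ideal of small jet differentials}\label{sec:small}

\begin{defn}\label{def:small}
A section $P\in H^0(\cE(l))$ is \emph{small} if there are $\theta>0$ and $C>0$ such that
$$\log\|P(f)(z)\|\leq-\theta G_r(z)+C\ell(r)$$
for all $f\in\Hol(\D,X)$, $\frac12\leq r<1$ and $|z|<r$.
\end{defn}

Since $\ell(r)\geq\log2$, additive constants are absorbed by the last term.

\begin{lem}\label{lem:small}
There is a radical quasi-coherent ideal $\cS\subset\cE$, stable under $d$ and containing the ideal of $X$, such that $H^0(\cS(l))$ is the space of small sections of $\cE(l)$ for every $l$.
\end{lem}

\begin{proof}
Sums of small sections are small. Let $P\in H^0(\cE(l))$ be small, with exponent $\theta$. Given $r$, put $R=(1+r)/2$. For $|z|<r$ we have $R-|z|\geq(1-r)/2$ and $G_R(z)\geq G_r(z)$.

Let $P_1$ be any section. We apply Definition \ref{def:small} to $P$ at the radius $R$, and \eqref{eq:jet} to $P_1$ with $\varepsilon=\theta/2$. This shows that $PP_1$ is small. Hence the small sections form a graded ideal of $\bigoplus_lH^0(\cE(l))$. Let $\cS$ be the associated sheaf.

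If all the $X_i^NP_1$ are small, then so is $P_1$, because $\max\|X_i\|\geq c_0$. Hence the sections of $\cS(l)$ are exactly the small ones. If a power of a section is small, then so is the section. Hence $\cS$ is radical. It clearly contains the ideal of $X$.

It remains to show that $P_2=X_i^{l+1}d(P/X_i^l)$ is small. In the chart $U_j$, put $p=P/X_j^l$ and $x=X_i/X_j$. Then $P_2=X_j^{l+1}(x\,dp-lp\,dx)$. Take $t$ and the chart from Lemma \ref{lem:jet}, with $\varepsilon=\theta/6$. By Cauchy's estimates and Lemma \ref{lem:jet} (2),
$$\log\|P_2(f)(z)\|\leq\log\frac Ct+\sup_{\D(z,t)}\log\|P(f)\|\leq-\frac\theta6G_R(z)+C\ell(r).$$
Thus $P_2$ is small.
\end{proof}

\section{Main proposition for the proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{pro}\label{pro:main}
No component of $\cS$ is of general type.
\end{pro}

The plan is as follows. A section as in Definition \ref{def:gt} has local liftings to $\cE$. Along a disc, these liftings agree up to exponentially small errors. We glue their logarithms by taking a maximum, as in Richberg's construction \cite{Ri}. We also truncate at a level above the errors. The truncation level is a negative multiple of $G_R$, so it is itself subharmonic. Then the maximum principle shows that the liftings are small.

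\begin{proof}
Suppose that a component $\fp$ has a non-zero section $q$ of $\sC\cR(-1)$.

\emph{Step 1.} There are finitely many $\gamma_0=1,\gamma_1,\ldots\in\sC$, and sections $Q_{i\alpha}\in\cE(-1)(U_i)$, such that $q=\sum_\alpha\gamma_\alpha Q_{i\alpha}$ on each $U_i$ meeting $|\fp|$. On the other charts we put $Q_{i\alpha}=0$. Write $\gamma_\alpha=b_\alpha/b_0$, where $b_\alpha\in H^0(\cE(l))$, $l\geq1$ and $b_0\notin\fp$. We multiply all the $b_\alpha$ by one section which lies in all the other components of $\cS$ but not in $\fp$. So we may assume that every $b_\alpha$ lies in those components. Put
$$Q_i=\sum_\alpha b_\alpha Q_{i\alpha}\in\cE(l-1)(U_i),\qquad w_{\alpha\beta}=b_\alpha db_\beta-b_\beta db_\alpha.$$
Then $Q_i\equiv b_0q$ modulo $\fp$. The sections $Q_i-Q_j$ and $w_{\alpha\beta}$ lie in $\fp$ and in all the other components. Hence they lie in $\cS$. We shall prove that every $Q_i$ lies in $\cS$. This contradicts $b_0q\neq0$.

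\emph{Step 2.} Let $f\in\Hol(\D,X)$ and $\frac12\leq r<R<1$. In Steps 2 and 3 we work on the closure of $\D(r)$, and we omit $f$ from the notation. Put
$$G=G_R,\qquad\Lambda=\ell(R)+\log\frac1{R-r},\qquad\|b\|^2=\sum\|b_\alpha\|^2.$$
Let $c_1=c_0/100$ and $\Omega_i=\{z:\|X_i\|\geq c_1\}$. On $\Omega_i$, multiplication by a fixed power of $X_i$ changes norms by bounded factors. So Lemma \ref{lem:small} gives $\theta_0\in(0,1]$ and $C_0>0$ such that
\begin{equation}\label{eq:err}
\|w_{\alpha\beta}\|\leq e^{-\theta_0G+C_0\Lambda},\qquad\|Q_i-Q_j\|\leq e^{-\theta_0G+C_0\Lambda}\ \text{ on }\Omega_i\cap\Omega_j.
\end{equation}
We fix
$$\eta=\frac1{4l},\qquad\theta=\frac{\eta\theta_0}4,\qquad\varepsilon=\frac\theta4.$$
After enlarging $C_0$, we have by \eqref{eq:jet}
\begin{equation}\label{eq:size}
\|b\|\leq e^{\varepsilon G+C_0\Lambda},\qquad\sum_\alpha\|Q_{i\alpha}\|\leq e^{\varepsilon G+C_0\Lambda}\ \text{ on }\Omega_i.
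\end{equation}

Where $X_i\neq0$, we define
$$u_i=\log\|Q_i\|-(1-\eta)\log\|b\|+\tfrac14\log\|X_i\|,$$
with $u_i=-\infty$ at the zeros of $b$. Since $\|Q_i\|\leq\|b\|\sum\|Q_{i\alpha}\|$, the function $u_i$ is continuous with values in $[-\infty,\infty)$. By \eqref{eq:size}, on $\Omega_i$ we have
\begin{equation}\label{eq:ui}
u_i\leq\eta\log\|b\|+\varepsilon G+C_0\Lambda\leq2\varepsilon G+2C_0\Lambda.
\end{equation}

Put $\psi=-\theta G+C_1\Lambda$, where $C_1\geq2C_0$ is a large constant. At a point of $\Omega_i$ where $u_i\geq\psi-1$, the first inequality of \eqref{eq:ui} gives
$$\log\|b\|\geq-\frac{\theta_0}2G+\frac{(C_1-C_0)\Lambda-1}\eta.$$
We also have $\log\|Q_i\|\geq u_i+(1-\eta)\log\|b\|$. So we can choose $C_1$, independently of $f$, $r$ and $R$, such that at all these points
\begin{equation}\label{eq:act}
\|b\|^2\geq e^{-\theta_0G+C_0\Lambda},\qquad\|Q_i\|\geq2e^{-\theta_0G+C_0\Lambda}.
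\end{equation}

\emph{Step 3.} Define
$$v(z)=\max\bigl(\psi(z),\ \max\{u_i(z):\|X_i\|(z)>c_1\}\bigr).$$
We claim that $v+\theta G+C|z|^2$ is subharmonic on $\D(r)$ for a suitable $C$.

Fix $z\in\D(r)$. If $z\notin\Omega_i$, or if $u_i(z)<\psi(z)$, then the index $i$ does not contribute to $v$ near $z$. Suppose next that $\|X_i\|(z)=c_1$ and $u_i(z)\geq\psi(z)$. Choose $j$ with $\|X_j\|(z)\geq c_0$. By \eqref{eq:err} and \eqref{eq:act}, we have $\|Q_j\|\geq\|Q_i\|/2$ at $z$. Therefore
$$u_j(z)-u_i(z)\geq\tfrac14\log100-\log2>0,$$
and again $i$ does not contribute near $z$. Thus, near $z$, the function $v$ is the maximum of $\psi$ and of finitely many $u_i$, each satisfying $\|X_i\|>c_1$ and $u_i\geq\psi-1$ near $z$.

Consider such an index $i$. Near $z$ we have $\cL\log\|b\|=\nu-l\mu$, where $\nu$ is the pull-back of the Fubini--Study form by $[b_0:b_1:\cdots]$. The density of $\nu$ is at most $\sum\|w_{\alpha\beta}\|^2/\|b\|^4$. By \eqref{eq:err} and \eqref{eq:act}, it is at most a constant. Hence
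$$\cL u_i\geq-(l-1)\mu+(1-\eta)l\mu-\nu-\tfrac14\mu=\tfrac12\mu-\nu.$$
Since $\theta\leq\frac12$, the function $u_i+\theta G+C|z|^2$ is subharmonic near $z$. The function $\psi+\theta G$ is constant. This proves the claim.

By \eqref{eq:ui}, we have $v\leq2\varepsilon G+C_1\Lambda$. So the maximum principle gives, for $|z|<r$,
$$v(z)+\theta G_R(z)\leq(\theta+2\varepsilon)(G_R(z)-G_r(z))+C\Lambda.$$
Recall that $2\varepsilon=\theta/2$. We conclude that
\begin{equation}\label{eq:two}
u_i(z)\leq-\theta G_r(z)+\frac\theta2(G_R(z)-G_r(z))+C\Lambda
\end{equation}
whenever $|z|<r$ and $\|X_i\|(z)>c_1$. Note that $u_i$ does not depend on $r$ and $R$.

\emph{Step 4.} Let $\frac12\leq r_0<1$ and $|z|<r_0$. We choose $r$ and $R$ by Lemma \ref{lem:borel}, applied to $g(r)=G_r(z)$. Then $\Lambda\leq\log(1+G_r(z))+C\ell(r_0)$. If $\|X_i\|(z)>c_1$, then \eqref{eq:two} yields
\begin{equation}\label{eq:one}
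u_i(z)\leq-\frac\theta4G_r(z)+C\ell(r_0)\leq-\frac\theta4G_{r_0}(z)+C\ell(r_0).
\end{equation}

Now let $\frac12\leq r<1$ and $|z|<r$, and choose $j$ with $\|X_j\|(z)\geq c_0$. We apply \eqref{eq:one} with $r_0=(1+r)/2$. We bound $\|b\|$ by \eqref{eq:jet} at the same radius, with $\theta/8$ in place of $\varepsilon$. This gives
$$\log\|Q_j(f)(z)\|\leq-\frac\theta8G_r(z)+C\ell(r).$$
Take $N$ such that every $X_i^NQ_i$ is a global section and every $(X_iX_j)^N(Q_i-Q_j)$ is a small global section. At $z$ we have
$$c_0^N\|X_i^NQ_i\|\leq\|Q_j\|+\|(X_iX_j)^N(Q_i-Q_j)\|.$$
Hence $X_i^NQ_i$ is small for every $i$. This is the required contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:hyp}}\label{sec:pf}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\fp_1,\dots,\fp_s$ be the components of $\cS$, where $s=0$ if $\cS=\cE$. Property (1) is Proposition \ref{pro:main}.

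A section $P$ as in (2) lies in $\cS$, so it is small. Put $r=(1+\rho)/2$. The Green function of $\D(r)$ is bounded below by a positive constant $c$ when both variables have modulus at most $\rho$. Hence $G_r(z)\geq c\,\Area_\rho(f)$ for $|z|\leq\rho$. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
The sections $g_\alpha$ and $g_\alpha W_{ij}$ belong to every $\fp_j$. So \eqref{eq:hyp} follows from Theorem \ref{thm:main}.

Let $(f_n)$ be a sequence which does not approach $Z$ locally uniformly. After passing to a subsequence, there are $\rho_0<1$ and points $|z_n|\leq\rho_0$ such that $h_Z(f_n(z_n))$ is bounded below by a positive constant. By \eqref{eq:hyp}, the areas $\Area_\rho(f_n)$ are bounded for every $\rho\in(\rho_0,1)$. By Lemma \ref{lem:area}, the sequence is equicontinuous. Thus $X$ is taut modulo $Z$.

We apply \eqref{eq:hyp} at $z=0$ to the composites of $f$ with the automorphisms of $\D$. This gives
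$$h_Z(f(z))\|f'(z)\|\leq\frac C{1-|z|^2}.$$
So the Kobayashi pseudodistance dominates a multiple of the length pseudodistance of $h_Z\|\cdot\|$. The latter separates a point outside $Z$ from every other point.

Finally, if all equations with support $X$ are of general type, then no $|\fp_j|$ is equal to $X$.
\end{proof}

\section{Demailly jet spaces and proof of Corollary \ref{cor:dem}}\label{sec:dem}

Let $\pi:Y\to X\subset\PP^M$ be a birational morphism from a projective manifold. Let $\fp$ be an equation with support $X$ such that $d\xi\neq0$. The point $\xi$ lifts to $\xi_0\in Y(K)$. Successive differentiation gives points $\xi_k=[d\xi_{k-1}]\in Y_k(K)$, which do not lie in $Y_k^{\rm sing}$. Let $B_k\subset Y_k$ be the Zariski closure of $\xi_k$.

A section of $\cO_{Y_k}(m)$ which is defined only on $B_k$ need not be a polynomial in the jets. The next lemma removes this difficulty by passing to jets of higher order. Its proof uses the non-archimedean form of the lemma on the logarithmic derivative.

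\begin{lem}\label{lem:conv}
Let $k,m\geq1$, and let $\tilde B$ be a desingularization of $B_k$. If the pull-back of $\cO_{Y_k}(m)\otimes\pi_k^*\pi^*\cO(-1)$ to $\tilde B$ has a non-zero section $\sigma$, then $H^0(\cR(-1))\neq0$.
\end{lem}

\begin{proof}
The vector $d\xi_{k-1}$ spans the fibre of $\cO_{Y_k}(-1)$ at $\xi_k$. So $q=\sigma\cdot(d\xi_{k-1})^m$ is a non-zero rational section of $\cR(-1)$. The point $\xi_k$ defines a rational map $\Spec\cR\dashrightarrow\tilde B$. Choose a non-zero $a\in H^0(\cR(l))$, $l\geq0$, such that this map and $q$ are regular on $\{a\neq0\}$. Put $n=l+1$.

\emph{Step 1.} We show that $aq^n$ is integral over $\cR$. We work on a chart $U_i$, we trivialize $\cO(1)$, and we write $R_0=\cR(U_i)$. Suppose that a valuation $v$ of $K$ is non-negative on $R_0$ and satisfies $v(aq^n)<0$. Since $q\in R_0[1/a]$, we have $v(a)>0$.

Let $\kappa$ be the residue field of the valuation ring
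$$\{x\in K:\ v(x)\geq-Nv(a)\text{ for some }N\in\mathbb N\}.$$
The formula $\bar v(x)=\sup\{t\in\mathbb Q:v(x)\geq tv(a)\}$ induces a real valuation on $\kappa$, which is trivial on $\C$. Write $|\cdot|=e^{-\bar v}$. We obtain a homomorphism $R_0[1/a]\to\kappa$, $x\mapsto\bar x$, such that $|\bar x|\leq1$ for $x\in R_0$, while $|\bar q|\geq e^{1/n}$.

Consider the Taylor homomorphism
$$\tau:R_0[1/a]\to\kappa[[z]],\qquad\tau(x)=\sum_j\overline{d^jx}\,\frac{z^j}{j!}.$$
It transforms $d$ into $d/dz$. The elements of $\tau(R_0)$ have coefficients of absolute value at most $1$. So they are analytic on the open unit disc over a complete algebraically closed extension of $\kappa$. Hence $\tau$ takes values in the field $\mathcal M$ of meromorphic functions on that disc, and it defines a point of $\tilde B(\mathcal M)$.

Let $\omega$ be the order of vanishing at a point of the disc, or the valuation given by the Gauss norm $|\cdot|_r$ of radius $r<1$. Since $\tilde B$ is projective, $\omega$ has a centre on $\tilde B$. The centre lies over $U_i$, because $\omega\geq0$ on $\tau(R_0)$. Near the centre, $\cO_{Y_k}(-1)$ has a frame $\sum e_b\,\partial/\partial y_b$ in local coordinates of $Y_{k-1}$, with $e_b=1$ for some $b$. Therefore $q=\sigma_0\,(dy_b)^m$, where $\sigma_0$ and $y_b$ are regular at the centre. Their images in $\mathcal M$ satisfy $\omega\geq0$.

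Taking for $\omega$ the orders of vanishing, we see that $\tau(q)$ has no poles. Taking the Gauss norms, and using $|y'|_r\leq|y|_r/r$, we get $|\tau(q)|_r\leq r^{-m}$. Thus $|\bar q|=|\tau(q)(0)|\leq r^{-m}$ for all $r<1$. This contradicts $|\bar q|\geq e^{1/n}$.

\emph{Step 2.} The section $q_1=aq^n$ has values in $\cO(-1)$. Let $\cR_J\subset\cR$ be generated by the jets of order at most $J$. For large $J$, Step 1 shows that $q_1$ is a section of the normalization of $\cR_J$, twisted by $\cO(-1)$. This normalization is finite over $\cR_J$. So its conductor has a non-zero global section $c$ with values in $\cO(l_1)$ for some $l_1\geq0$. Then $cq_1^{l_1+1}$ is a non-zero section of $\cR(-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dem}]
By Stein factorization, there is a birational morphism $\pi:Y\to X$ to a projective variety without rational curves. Let $\fp$ be an equation with support $X$. We show that $\fp$ is of general type. By Lemma \ref{lem:alg}, we may assume $d\xi\neq0$.

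Let $r_k$ be the generic rank of $TB_k\cap V_k$. This space contains $d\xi_k$. Hence $r_k\geq1$ and $B_{k+1}\subset B_k^{(1)}$. On the other hand, the image of a fibre of $V_{k+1}$ in $TY_k$ is a line. Therefore
$$r_{k+1}\leq1+\dim B_{k+1}-\dim B_k\leq1+\dim B_k^{(1)}-\dim B_k=r_k.$$
So $r_k$ is eventually constant, and $B_{k+1}=B_k^{(1)}$ for all large $k$.

By (D), some $\cO_{Y_k}(m)\otimes\pi_k^*H^{-1}$ has a non-zero section on a desingularization of $B_k$. We multiply its $t$-th power by a non-zero section of $H^t\otimes\pi^*\cO(-1)$, where $t$ is large. The product is non-zero because $B_k$ dominates $Y$. By Lemma \ref{lem:conv}, $\fp$ is of general type.

Now Theorem \ref{thm:hyp} shows that $X$ is hyperbolic modulo some $Z\subsetneqq X$. Since $\pi$ decreases the Kobayashi pseudodistance, $Y$ is hyperbolic modulo the union of $\pi^{-1}(Z)$ and the exceptional locus of $\pi$.
\end{proof}

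\section{Proof of Corollary \ref{cor:ab}}\label{sec:ab}

We embed $A\times Y$ in $\PP^M$. It contains no rational curve. Let $\fp$ be an equation on $X$ which is not of general type. We show that $|\fp|$ is invariant under a non-zero abelian subvariety of $A$.

Write $\xi=(\xi_A,\xi_Y)$. Let $L$ be the field of Lemma \ref{lem:alg}. It is a differential field containing $\sC$. The invariant $1$-forms of $A$ and the symmetric differentials of $Y$ define global sections of $\cR$. Hence the logarithmic derivative $d\xi_A\in\mathrm{Lie}(A)\otimes K$ is defined over $L$.

The point $\xi_Y$ is also defined over $L$. If $d\xi_Y=0$, then it is defined over $\sC$. Otherwise the symmetric differentials of a large degree give homogeneous coordinates for the point $[d\xi_Y]$ of $P(TY)$. It follows that $K=L(\xi_A)$. By Lemma \ref{lem:alg}, $K$ is transcendental over $L$.

We adjoin to $K$ and $L$ the algebraic closure $\bar\sC$ of $\sC$. Then both fields have $\bar\sC$ as their field of constants. We use the following theorem of Kolchin \cite[Ch.~VI, \S7]{Kol}. An extension with no new constants, generated by a point of $A$ whose logarithmic derivative lies in the base field, is strongly normal. Its differential automorphisms act on this point by translations, and they form a closed subgroup of $A(\bar\sC)$ whose dimension is the transcendence degree.

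The identity component of this group is thus a non-zero abelian subvariety. By the rigidity of abelian subvarieties, it comes from an abelian subvariety $B\subset A$ over $\C$. For $b\in B$, the points $\xi$ and $(\xi_A+b,\xi_Y)$ are conjugate over $\C$, so they have the same Zariski closure. Hence $|\fp|$ is $B$-invariant.

Therefore the set $\bigcup|\fp_j|$ of Theorem \ref{thm:hyp} is contained in $Z$. Conversely, every point of $Z$ lies on an entire curve in $X$, and hence in $\bigcup|\fp_j|$. So the two sets are equal, and Theorem \ref{thm:hyp} applies. If $Z=X$, then $X=|\fp_j|$ for some $j$. In this case $X$ is invariant under a non-zero abelian subvariety, and it is not of general type. \qed

\begin{rem}\label{rem:blow}
Let $X$ be the blow-up at one point of a surface with ample cotangent bundle. The argument above for $\xi_Y$, together with Lemma \ref{lem:alg}, shows that every equation with support $X$ is of general type. But $X$ is not taut modulo any $Z\subsetneqq X$. Indeed, take local coordinates at the point such that the lift of the first axis is not contained in $Z$. The lifts of the discs $z\mapsto(z,1/n)$ have no convergent subsequence, and they do not approach $Z$.
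\end{rem}

\section{Proof of Theorem \ref{thm:gg}}\label{sec:gg}

In this section rational curves are allowed. Replacing a jet differential by a power, we may take $H=\cO(1)$ for some projective embedding of $Y$. The assertion does not depend on the embedding. We begin with the well known pointwise form of Theorem \ref{thm:van}.

\begin{lem}\label{lem:schwarz}
Let $P$ be a jet differential on $Y$ with values in $\cO(-1)$. Then $\|P(f)(z)\|\leq C$ for all $f\in\Hol(\D,Y)$ and $|z|\leq\frac12$.
\end{lem}

\begin{proof}
By rescaling, it suffices to treat $z=0$. Put $T(r)=G_r(0)$. Jensen's formula gives
$$\log\|P(f)(0)\|+T(r)\leq\int_0^{2\pi}\log\|P(f)(re^{i\phi})\|\frac{d\phi}{2\pi}.$$
Fix $y\in Y$. Choose finitely many quotients $\varphi_j$ of linear forms, all regular and non-zero at $y$, with the following property: near every point of $Y$, some of them are non-vanishing local coordinates. Then
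$$\|P(f)\|\leq C\Bigl(1+\sum_{j,\,i\leq k}\bigl|(\varphi_j\circ f)^{(i)}/(\varphi_j\circ f)\bigr|\Bigr)^m,$$
where $k$ and $m$ depend only on $P$.

Suppose that $f(0)$ is near $y$. Then $\log|\varphi_j(f(0))|$ is bounded, and the characteristic of $\varphi_j\circ f$ is at most $T+C$. By the lemma on the logarithmic derivative \cite[Ch.~4]{Ya}, the integral above is at most
$$C\Bigl(1+\log^+T(R)+\log\frac1{R-r}\Bigr)\qquad(\tfrac12\leq r<R<1).$$
We choose $r$ and $R$ by Lemma \ref{lem:borel}, with $g=T$ and $r_0=\frac12$. Then
$$\log\|P(f)(0)\|\leq-T(r)+C\log(1+T(r))+C\leq C.$$
We conclude by the compactness of $Y$.
\end{proof}

We now prove the theorem. The sets $\overline{E_k}$ decrease, so $Z=\overline{E_k}$ for some $k$. By the Noetherian property, there are homogeneous jet differentials $P_1,\dots,P_s$ of order at most $k$ and of positive weight, with values in $\cO(-1)$, which have the following property. Every common zero either lies over $Z$ or has zero first derivative.

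Let $y_b$ be local \'etale coordinates on $Y$. By the Nullstellensatz, $(g_\alpha y_b')^N=\sum_iP_iR_i$ locally, for some $N\geq2$. Here the $R_i$ are polynomials in the jets, and we may take them homogeneous of weight less than $N$. Write $h=h_Z$. We cover $Y$ by finitely many relatively compact parts of such charts, and we apply Lemma \ref{lem:schwarz}. For $|z|\leq\frac12$ we obtain
\begin{equation}\label{eq:hold}
h(f(z))\|f'(z)\|\leq C\Bigl(1+\max_{b,\,1\leq j\leq k}|(y_b\circ f)^{(j)}(z)|^{1/j}\Bigr)^{1-1/N}.
\end{equation}

Put $x=f(0)$, and suppose that $h(x)>0$. There is a constant $c>0$ such that the closed ball $\mathbb B$ of radius $ch(x)$ about $x$ lies in one of these charts, and $h\geq h(x)/2$ on $\mathbb B$. Let $\delta\leq\frac12$ be maximal with $f(\D(\delta))\subset\mathbb B$. By Cauchy's estimates and \eqref{eq:hold},
$$\|f'(z)\|\leq Ch(x)^{-1}(\delta-|z|)^{-1+1/N}\qquad(|z|<\delta).$$
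The right hand side is integrable along radii.

If $\delta<\frac12$, then $f$ reaches $\partial\mathbb B$ at some point of the circle $|z|=\delta$. Integrating along the corresponding radius, we get $ch(x)\leq Ch(x)^{-1}\delta^{1/N}$. So in all cases $\delta\geq h(x)^{2N}/C$. Cauchy's estimate on $\D(\delta)$ now gives $\|f'(0)\|\leq Ch(x)^{-2N}$. This is the inequality of Theorem \ref{thm:gg} with $a=2N$. The hyperbolicity modulo $Z$ follows as in Section \ref{sec:pf}. \qed

\end{document}
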